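# Singular continuous spectrum of the Neumann–Poincaré operator: absent for polyhedra, generic for Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Neumann–Poincaré operator of a Lipschitz polyhedron in any dimension $n\ge3$ has no singular continuous spectrum, and that its weighted resolvent continues analytically across the real axis outside a closed countable set. The result extends to periodic polyhedral composites, conical tips and curved edges of constant angle. It yields a limiting absorption principle for Maxwell's equations. In the opposite direction, a generic Lipschitz perturbation of a flat piece of boundary produces an interval of purely singular continuous spectrum, in every dimension $n\ge2$.

## 1. The problem and the results

Let $D$ be a connected open subset of $\mathbb R^n$ or a flat torus. Let $\mathcal G$ be the closure of $\nabla C_c^\infty(D)$ in $L^2(D;\mathbb C^n)$, and let $\Pi$ be the orthogonal projection onto $\mathcal G$. For real $a\in L^\infty(D)$ put
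$$T=\Pi a|_{\mathcal G},\qquad R(\lambda)=(T-\lambda)^{-1}\Pi .$$
The operator $T$ is self-adjoint, and $\nabla u=R(\lambda)F$ solves $\operatorname{div}((a-\lambda)\nabla u)=\operatorname{div}F$.

Suppose $D=\mathbb R^n$ and $a=1_\Omega$, with $\Omega$ a bounded Lipschitz domain. Apart from subspaces on which it equals $0$ or $1$, $T$ is then unitarily equivalent to $\frac12-\mathcal K^*$ [10, 12]. Here $\mathcal K^*$ is the Neumann–Poincaré operator on $H^{-1/2}(\partial\Omega)$ with its energy norm (on mean-zero densities if $n=2$). We ask when $\mathcal K^*$ has singular continuous spectrum.

### Previous results

For smooth domains $\mathcal K^*$ is compact. In the plane, Kang, Lim and Yu [11] diagonalised it for a lens. Perfekt [15] proved a limiting absorption principle and absence of singular continuous spectrum for planar domains with a corner.

In three dimensions, the essential spectrum is known as a set for rotationally symmetric conical points [9], the infinite wedge [14] and Lipschitz polyhedra [6]. Infinitely many embedded eigenvalues can occur [13]. Helsing and Perfekt [10] computed the spectral density for the polarizability of the cube numerically, noting the possible presence of a singular part. Limiting absorption at an isolated conical tip is treated in [2, 3], and the case of an edge is left open in [2].

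To my knowledge, singular continuous spectrum had not been excluded for any bounded polyhedron in dimension $n\ge3$, and had not been shown to occur for any Lipschitz domain. (The numerical study [8] uses the term for embedded eigenvalues.)

### New results

Call $a$ *admissible* if it has compact support in $D$ and is of one of the following types.

**(P)** Near each point, $a$ is constant on each component of the complement of finitely many hyperplanes. No Lipschitz condition is imposed. Let $\Sigma$ be the set of points near which $a$ is neither constant nor two-valued with a single plane interface.

**(C)** $n=3$ and $a=1_\Omega$. Each boundary point has a smooth chart, centred at that point, in which $\Omega$ is a cone. This cone is either a Lipschitz polyhedral cone (half-spaces and wedges included) or the cone over a smooth domain of $S^2$. The dihedral angle is constant along each edge. Let $\Sigma$ be the set of edge points, vertices and tips.

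Type (P) includes all polyhedra and the three-dimensional checkerboard. Type (C) includes finite circular cylinders, circular cones and lenses. Put $\rho=\min(1,\operatorname{dist}(\cdot,\Sigma))$.

**Theorem A.** *Let $n\ge3$ and let $a$ be admissible. There is a closed countable set $\mathcal T\subset\mathbb R$, depending only on the tangent cones of $a$, with the following properties.*

1. *Eigenvalues of $T$ outside $\mathcal T$ have finite multiplicity and can accumulate only at $\mathcal T$. Thus $Z=\mathcal T\cup\sigma_p(T)$ is closed and countable.*
2. *For every $\gamma>0$, the function $\rho^\gamma R(\lambda)\rho^\gamma$, with values in the bounded operators on $L^2$, continues holomorphically from $\operatorname{Im}\lambda>0$ across $\mathbb R\setminus Z$.*
3. *$T$ has no singular continuous spectrum, and $\sigma_{ac}(T)$ is the set of condensation points of $\sigma(T)$.*

For a simply connected Lipschitz polyhedron in $\mathbb R^3$, $\sigma_{ess}(\mathcal K^*)$ is a nondegenerate interval [6]. Hence $\sigma_{ac}(\mathcal K^*)=\sigma_{ess}(\mathcal K^*)$.

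The polarizability of an inclusion, and the effective permittivity of a periodic composite, are represented by the spectral measure of $\Pi(1_\Omega e)$, $e\in\mathbb R^n$. Since $1_\Omega e\in\rho^\gamma L^2$ for small $\gamma$, this measure is the sum of a pure point measure and a density that is real analytic off $Z$.

**Corollary.** *Let $D\subset\mathbb R^3$ be a bounded Lipschitz domain and let $1_\Omega$ be admissible, with $\Omega$ open and nonempty. Let $\varepsilon=\kappa$ in $\Omega$ and $\varepsilon=1$ elsewhere, and fix $\omega,\gamma>0$. For $\operatorname{Im}\kappa>0$ let $S_\kappa f=E\in H_0(\operatorname{curl},D)$ solve*
$$\operatorname{curl}\operatorname{curl}E-\omega^2\varepsilon E=f .$$
*Then $\rho^\gamma S_\kappa\rho^\gamma:L^2\to L^2$ continues holomorphically across all but countably many $\kappa<0$.*

For the opposite result, fix $n\ge2$ and $M>0$. Fix a bounded smooth domain with connected exterior that coincides with $\{x_n<0\}$ in the cylinder $\{|x'|<2,\ |x_n|<M+1\}$. Let $\mathcal X_M$ be the space of real $M$-Lipschitz functions $\varphi(x')$ vanishing for $|x'|\ge1$, with the uniform metric. Define $\Omega_\varphi$ by replacing $\{x_n<0\}$ with $\{x_n<\varphi(x')\}$ in the cylinder.

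**Theorem B.** *Let $0<\alpha<\arctan M$. For $\varphi$ in a dense $G_\delta$ subset of $\mathcal X_M$, the spectrum of the Neumann–Poincaré operator of $\Omega_\varphi$ contains $(-\frac{\alpha}{2\pi},0)$ and is purely singular continuous there.*

Theorem A does not exclude embedded eigenvalues, and it does not cover edges of varying angle.

### Method

The starting point is the idea of Bonnet-Ben Dhia, Chesnel and Rihani [2], which goes back to [1] in the plane. Fredholmness at a critical contrast is restored by adding to a weighted space the outgoing "black-hole" singularities, those that acquire finite energy under absorption.

Along an edge these singularities form an infinite-dimensional space, and where edges meet there is no explicit list of them. We replace the list by the range of a holomorphic parametrix that has finite energy under absorption, and we construct it by induction on the dimension. The induction uses the Floquet transform for dilations, as in [5], and contour deformation in the Floquet parameter, as in [7].

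Theorem B combines a flux identity for black-hole waves with Simon's Baire category method [16].

## 2. Outgoing parametrices

Fix $0<\beta<1/n$ and $r\in(2n,2/\beta)$. All dimensions $m$ below are at most $n$. A *weight* is a function with $0<w\le1$ almost everywhere and $w^{-1}\in L^r_{loc}$, uniformly over unit cubes in the case of $\mathbb R^m$. Our weight is $w=\rho^\beta$ unless stated otherwise. It qualifies because $\Sigma$ has codimension at least two and $\beta r<2$.

We use two settings.

* On $\mathbb R^m$ or a closed Riemannian manifold, $H=H^1$ and $\|u\|_Y=\|w(u,\nabla u)\|_{L^2}$.
* On the open set $D$ of Theorem A, $H$ is the completion of $C_c^\infty(D)$ in $\|\nabla u\|_{L^2}$, and $\|u\|_Y^2=\|w\nabla u\|^2_{L^2}+\|wu\|^2_{L^2(O)}$. Here $O\Subset D$ is an open neighbourhood of $\operatorname{supp}a$. Cutoffs and lower-order coefficients are supported in $O$.

Let $Y$ be the completion of $H$ in $\|\cdot\|_Y$, and let $X=Y^*\subset H^*$ be its antidual. A *cutoff* is a real, compactly supported Lipschitz function. Define $L_\lambda:H\to H^*$ by the form given in coordinates by
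$$\langle L_\lambda u,v\rangle=\int(a-\lambda)B\nabla u\cdot\nabla\bar v .$$
The matrix $B$ is real, symmetric, bounded and uniformly positive, and $B=I$ in Euclidean coordinates. On $\mathbb R^m$ we also use $M_\lambda=L_\lambda+(a-\lambda)$. It is invertible for $\operatorname{Im}\lambda>0$ by Lax–Milgram. We write $P_\lambda$ for either operator.

**Lemma 1.** *A form $\int(b\cdot\nabla u\,\bar v+u\,c\cdot\nabla\bar v+e\,u\bar v)$ with bounded, compactly supported coefficients defines a compact operator $Y\to X$. On $\mathbb R^m$ it suffices that the coefficients be bounded and tend to zero at infinity.*

*Proof.* Put $1/p=1/2+1/r$. On a cube, Hölder's inequality gives
$$\|f\|_{L^p}\le C\|wf\|_{L^2},\qquad \|w^{-1}f\|_{L^2}\le C\|f\|_{L^{p'}}. \tag{1}$$
Since $1/p-1/p'=2/r<1/m$, the embedding $W^{1,p}\subset L^{p'}$ is compact on cubes. Thus $u\mapsto w^{-1}cu$ is compact from $Y$ to $L^2$. For decaying $c$, sum over unit cubes to see that the tail has small norm. The terms with $b$ and $e$ are treated in the same way. ∎

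In particular, Lemma 1 applies to the commutator
$$\langle[P_\lambda,\psi]u,v\rangle=\int(a-\lambda)B\nabla\psi\cdot(u\nabla\bar v-\bar v\nabla u).$$

**Definition.** Let $\lambda_0\in\mathbb R$. A *parametrix for the multiplier $\chi$ at $\lambda_0$* consists of holomorphic families $Q(\lambda):X\to Y$ and $K(\lambda):X\to X$ on a disc $\mathbb D$ centred at $\lambda_0$, with $K(\lambda)$ compact. For $\lambda\in\mathbb D_+=\mathbb D\cap\{\operatorname{Im}\lambda>0\}$, we require them to extend to bounded operators
$$Q(\lambda):H^*\to H,\quad K(\lambda):H^*\to X,\qquad\text{with}\quad P_\lambda Q(\lambda)=\chi+K(\lambda). \tag{2}$$
A point $x$ is *regular at $\lambda_0$* if some cutoff equal to $1$ near $x$ has a parametrix at $\lambda_0$.

Condition (2) is our radiation condition. Parametrices can be added. The set of $\lambda_0$ at which a given point is regular is open.

**Lemma 2.** *Let $x$ be regular at $\lambda_0$.*

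*(a) Every cutoff supported close enough to $x$ has a parametrix. Regularity depends only on the germ of the form and, up to bounded factors, the germ of $w$. It is invariant under bi-Lipschitz changes of coordinates.*

*(b) Regularity persists if $B$ is multiplied by a positive Lipschitz function $h$, or if $L_\lambda$ and $M_\lambda$ are interchanged.*

*(c) It persists if $B$ is replaced by $B'$, where $|B'(y)-B(y)|=o(w(y)^2)$ as $y\to x$.*

*Proof.* (a) For cutoffs $\psi,\psi'$,
$$P_\lambda\psi Q\psi'=\psi\chi\psi'+\psi K\psi'+[P_\lambda,\psi]Q\psi' .$$
Take $\psi=\chi=1$ on $\operatorname{supp}\psi'$. By Lemma 1 this is a parametrix for $\psi'$, and it involves only functions supported in $\operatorname{supp}\psi$.

(b) Localise $Q$ as in (a). The new operator differs from $hP_\lambda$, respectively $P_\lambda$, by lower-order terms. Use $Qh^{-1}$, respectively $Q$.

(c) Let $V_\lambda$ be the operator of the form $\int_U(a-\lambda)(B'-B)\nabla u\cdot\nabla\bar v$, where $U$ is a small ball about $x$ on which $\chi=1$. Its norm from $Y$ to $X$ tends to zero with the radius of $U$. After shrinking $\mathbb D$ and $U$, we have $\|VQ\|_{X\to X}\le\frac12$. Moreover,
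$$(P+V)Q=\chi(I+VQ)+K .$$
Multiply on the right by $(I+VQ)^{-1}=I-(I+VQ)^{-1}VQ$. For $\lambda\in\mathbb D_+$ the last expression is bounded on $H^*$, so (2) is preserved. Finally, $P+V$ has the required germ. ∎

An operator-valued function is *meromorphic* if it is locally a holomorphic function divided by a nonzero scalar holomorphic function.

**Lemma 3.** *Suppose the multiplier $1$ has a parametrix on $\mathbb D$. Let $C(\xi,\lambda):Y\to X$ be compact and holomorphic on $\mathbb C\times\mathbb D$, and put $A=P_\lambda+C$. Suppose the open set*
$$U_0=\{(\xi,\lambda)\in\mathbb C\times\mathbb D_+:\ A:H\to H^*\text{ is invertible}\}$$
*is nonempty. Then $A^{-1}:X\to Y$ extends meromorphically from $U_0$ to $\mathbb C\times\mathbb D$. If $C$ does not depend on $\xi$, the principal parts at the poles in $\lambda$ have finite rank.*

*Proof.* On $U_0$ we have $AQ=I+K_1$, where $K_1=K+CQ$. Note that $A$ maps $C_c^\infty$ into $X$, because $w^{-1}\in L^2_{loc}$.

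Fix a point of $U_0$. We claim that at this point
$$(I+K_1)X+AC_c^\infty=X. \tag{3}$$
Given $f\in X$, choose $\phi_j\in C_c^\infty$ with $f_j=f-A\phi_j\to0$ in $H^*$. Then $f=(I+K_1)f_j+A\phi_j-K_1f_j$, and $K_1f_j\to0$ in $X$ by (2). So the left side of (3) is dense. It is also closed, since it contains a closed subspace of finite codimension.

The operator $I+K_1$ has index zero. By (3) there is a finite-rank operator $F:X\to C_c^\infty$ such that, at the chosen point, $AF$ has range complementary to $(I+K_1)X$ and is injective on $\ker(I+K_1)$. Put $K_2=K_1+AF$. This is a holomorphic compact family, $I+K_2$ is invertible at the chosen point, and $A(Q+F)=I+K_2$ on $U_0$.

By the analytic Fredholm theorem, $(I+K_2)^{-1}$ is meromorphic. The usual proof works in two variables: a local Schur complement reduces inversion to that of a finite matrix, whose determinant cannot vanish identically, by connectedness. The required extension is $(Q+F)(I+K_2)^{-1}$. ∎

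## 3. Passing to the apex of a cone

**Lemma 4.** *Let $b(\xi,\lambda)$ be meromorphic on $\mathbb C\times\mathbb D$ and $1$-periodic in $\xi$. Suppose it is holomorphic near $(\mathbb R\setminus\mathbb Z)\times\mathbb D_+$ and satisfies $\|b\|\le1/\operatorname{Im}\lambda$ on that set. Put*
$$c_k(\lambda)=\int_0^1e^{2\pi ik\xi}b(\xi,\lambda)\,d\xi\qquad(k\in\mathbb Z,\ \lambda\in\mathbb D_+).$$
*For all real $\lambda_1\in\mathbb D$ outside a countable set, and every $s>0$, the $c_k$ continue holomorphically to a common disc about $\lambda_1$, on which $\|c_k\|\le Ce^{2\pi s|k|}$.*

*Proof.* By Weierstrass preparation, $\mathbb C\times\mathbb D$ is covered by countably many bidiscs on which $b$ has a denominator $(\lambda-\lambda_*)^lW(\xi,\lambda)$, with $W$ a monic polynomial in $\xi$. Outside a discrete set of $\lambda$, the distinct roots of $W$ are locally holomorphic and have constant multiplicities.

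We thus obtain a countable set $S$ and countably many holomorphic functions $g$, on discs centred on $\mathbb R$, with the following property. For real $\xi_0$ and real $\lambda_1\notin S$, either $b$ is holomorphic at $(\xi_0,\lambda_1)$, or near this point
$$b=\frac{N(\xi,\lambda)}{(\xi-g(\lambda))^q},\qquad g(\lambda_1)=\xi_0,$$
with $N$ holomorphic. Add to $S$ the real zeros of $\operatorname{Im}g$, for each $g$ that is not real on the real axis. Add also the critical points of each nonconstant $g$. The set $S$ remains countable.

Fix a real $\lambda_1\notin S$. If $g$ is constant, the bound on $b$ shows that $N$ is divisible by $(\xi-\xi_0)^q$, so the singularity is removable. There remain finitely many real poles $\xi_j$ modulo $1$. For each of them, $g_j$ is real on the real axis and $g_j'(\lambda_1)\ne0$. Hence $\operatorname{Im}g_j(\lambda)$ has the sign of $g_j'(\lambda_1)$ for $\lambda\in\mathbb D_+$ near $\lambda_1$.

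Deform the contour $\mathbb R/\mathbb Z$ by a small semicircle of radius at most $s$ around each $\xi_j$, on the opposite side. By Cauchy's theorem, $c_k(\lambda)$ is unchanged for these $\lambda$. On the new contour, $b$ is holomorphic and bounded for $\lambda$ in a full disc about $\lambda_1$. ∎

**Proposition 5.** *Let $m\ge2$, let $a$ be homogeneous of degree zero on $\mathbb R^m$, and let $B=I$. Let $\Sigma\ni0$ be a closed cone contained in finitely many subspaces of codimension two. If every $x\ne0$ is regular at $\lambda_0$, then $0$ is regular at all but countably many real points near $\lambda_0$.*

*Proof.* **Step 1: a compact quotient.** Write $x=e^t\theta$ with $\theta\in S^{m-1}$. Let $\mathcal N=(\mathbb R/2\pi\mathbb Z)\times S^{m-1}$, with weight $w_0=\operatorname{dist}(\theta,\Sigma)^\beta$. In the local coordinate $x$, the product metric gives $B=|x|^{2-m}I$. By Lemma 2, every point of $\mathcal N$ is regular at $\lambda_0$. A partition of unity then gives a parametrix for $1$ on $\mathcal N$.

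Define
$$\nabla_\xi U=\theta\,(\partial_t+1-\tfrac m2+i\xi)U+\nabla_\theta U,\qquad A(\xi,\lambda)=\nabla_{\bar\xi}^*(a-\lambda)\nabla_\xi .$$
The operator $A$ differs from $L_\lambda$ by lower-order terms that are polynomial in $(\xi,\lambda)$. For $\xi\in\mathbb R\setminus\mathbb Z$, Fourier series in $t$ show that $\|\nabla_\xi U\|$ is equivalent to the $H^1(\mathcal N)$ norm. So $A$ is invertible if in addition $\operatorname{Im}\lambda>0$.

For such $(\xi,\lambda)$, the operator $\hat R=\nabla_\xi A^{-1}\nabla_{\bar\xi}^*$ is the resolvent of the compression of $a$ to $\operatorname{Ran}\nabla_\xi$, extended by zero. Hence $\|\hat R\|\le1/\operatorname{Im}\lambda$. By Lemma 3,
$$b(\xi,\lambda)=w_0e^{i\xi t}\hat R(\xi,\lambda)e^{-i\xi t}w_0\qquad(0\le t<2\pi)$$
extends meromorphically to $\mathbb C\times\mathbb D$. It is periodic because $\nabla_{\xi+1}=e^{-it}\nabla_\xi e^{it}$. Thus Lemma 4 applies.

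**Step 2: the resolvent near the apex.** The map $F\mapsto|x|^{m/2}F$ is unitary from $L^2(\mathbb R^m)$ to $L^2(\mathbb R\times S^{m-1})$. It sends $\nabla(|x|^{1-m/2}U)$ to $\nabla_0U$. Since $C_c^\infty(\mathbb R^m\setminus0)$ is dense in $H^1(\mathbb R^m)$, it sends $\mathcal G$ onto the closure of $\nabla_0H^1(\mathbb R\times S^{m-1})$.

The Floquet transform
$$\mathcal FU(\xi;t,\theta)=\sum_ke^{-i\xi(t+2\pi k)}U(t+2\pi k,\theta),\qquad 0<\xi<1,$$
is unitary on $L^2$. It maps $H^1$ onto $L^2((0,1);H^1(\mathcal N))$ and intertwines $\nabla_0$ with $\nabla_\xi$. It therefore identifies $\mathcal G$ with $\int^\oplus\operatorname{Ran}\nabla_\xi\,d\xi$, and $R(\lambda)$ with $\int^\oplus\hat R(\xi,\lambda)\,d\xi$.

It follows that the block of $w_0R(\lambda)w_0$ from the cell $\{2\pi l\le t<2\pi(l+1)\}$ to the $k$-th cell is $c_{k-l}(\lambda)$. The unit ball $\mathbb B$ consists of the cells with negative index, and there $w=e^{\beta t}w_0$. Take $\lambda_1$ as in Lemma 4, and $s<\beta$. Since
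$$\sum_{k,l<0}e^{2\pi\beta(k+l)}e^{2\pi s|k-l|}<\infty,$$
the operator $W(\lambda)=1_{\mathbb B}wR(\lambda)w1_{\mathbb B}$ continues holomorphically across $\lambda_1$.

**Step 3: a parametrix.** Fix a real $\phi\in C_c^\infty(\mathbb B)$ with integral $1$. For a cutoff $\chi$ supported in $\mathbb B$, define $J_\chi:\mathcal G\to H$ by $J_\chi\nabla v=\chi(v-\int\phi v)$. By (1) and the Sobolev–Poincaré inequality,
$$\|J_\chi\nabla v\|_Y\le C\|1_{\mathbb B}w\nabla v\|_{L^2}.$$
So $J_\chi=J'_\chi1_{\mathbb B}w$ on $\mathcal G$, for some bounded $J'_\chi:L^2\to Y$.

Take such cutoffs with $\chi=1$ near $0$ and $\tilde\chi=1$ near $\operatorname{supp}\chi$. For $\operatorname{Im}\lambda>0$ put $\tilde Q=J_{\tilde\chi}(T-\lambda)^{-1}J_\chi^*:H^*\to H$. On $X$ this equals $J'_{\tilde\chi}W(\lambda)(J'_\chi)^*$, so it continues across $\lambda_1$ as a map $X\to Y$.

If $\nabla u=(T-\lambda)^{-1}J_\chi^*f$, then $L_\lambda u=\chi f-\langle f,\chi\rangle\phi$ in distributions. Therefore
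$$L_\lambda\chi\tilde Qf=\chi^2f-\langle f,\chi\rangle\chi\phi+[L_\lambda,\chi]\tilde Qf .$$
By Lemma 1, this is a parametrix for $\chi^2$ at $\lambda_1$. ∎

## 4. Polyhedral cones

**Proposition 6.** *Let $a$ be constant on each component of the complement of finitely many hyperplanes through $0$ in $\mathbb R^m$. Then $M_\lambda^{-1}:X\to Y$ continues holomorphically across every real $\lambda_0$ outside a countable set. In particular, all points of $\mathbb R^m$ are regular at each such $\lambda_0$.*

*Proof.* The last assertion follows from the first by taking $Q=M_\lambda^{-1}\chi$ and $K=0$. Put $\mathcal D_\mu u=(\mu u,\nabla u)$. Since $w\mathcal D_1:Y\to L^2$ is an isometry, the first assertion is equivalent to the continuation of $w\mathcal D_1M_\lambda^{-1}\mathcal D_1^*w$ on $L^2$. We use induction on $m$.

**Dimension one.** Here $w=1$, and $a$ takes values $a_\pm$ on $\mathbb R_\pm$. The orthogonal decomposition
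$$H^1(\mathbb R)=H^1_0(\mathbb R_-)\oplus H^1_0(\mathbb R_+)\oplus\mathbb Ce^{-|x|}$$
diagonalises $M_\lambda$. It is invertible unless $\lambda$ is $a_-$, $a_+$ or $(a_-+a_+)/2$.

**Cones with an invariant direction.** Let $m\ge2$ and suppose that, after a rotation, $a=a'(x')$ is independent of $x_m$. Then so is $w$. On $\mathbb R^{m-1}$ put
$$G_\mu(\lambda)=\mathcal D_\mu\big(\mathcal D_\mu^*(a'-\lambda)\mathcal D_\mu\big)^{-1}\mathcal D_\mu^* .$$
Take the Fourier transform in $x_m$, with dual variable $k$, and set $\mu=(1+k^2)^{1/2}$. The fibre of $\mathcal D_1M_\lambda^{-1}\mathcal D_1^*$ is $\iota_kG_\mu\iota_k^*$, where $\iota_k(f,F)=(f/\mu,F,ikf/\mu)$ is a pointwise isometry.

Let $U_\mu f=\mu^{(m-1)/2}f(\mu\,\cdot)$. Scaling gives $G_\mu=U_\mu G_1U_\mu^{-1}$, so
$$wG_\mu w=h_\mu U_\mu(wG_1w)U_\mu^{-1}h_\mu,\qquad h_\mu(x')=\frac{w(x')}{w(\mu x')}\le1 .$$
By induction, $wG_1w$ continues across all but countably many points. At those points all fibres continue to a common disc with a common bound, and hence so does their direct integral.

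**General cones.** If $a$ has no invariant direction, then $0\in\Sigma$. In a conic neighbourhood of any $\theta\in S^{m-1}$, $a$ agrees with a coefficient that is invariant in the direction $\theta$. That coefficient is obtained by keeping only the hyperplanes containing $\theta$.

Choose finitely many such open cones $C_j$ covering $\mathbb R^m\setminus0$, with coefficients $a_j$ and operators $M_{j,\lambda}$. The weights of $a$ and $a_j$ are comparable on each closed subcone of $C_j$ with a ball about $0$ removed. By the previous case, for $\lambda_0$ outside a countable set, all $M_{j,\lambda}^{-1}$ continue across $\lambda_0$ and all $x\ne0$ are regular. By Proposition 5 and the Lindelöf property of $\mathbb R$, the origin is also regular outside a countable set.

Fix $\lambda_0$ outside these sets. Let $\chi_0$ be a cutoff equal to $1$ near $0$ that has a parametrix. Write $1-\chi_0=\sum_j\chi_j$, using a partition of unity homogeneous of degree zero and subordinate to the $C_j$. Choose smooth $\psi_j$ equal to $1$ on $\operatorname{supp}\chi_j$, supported in a closed subcone of $C_j$, vanishing near $0$ and homogeneous of degree zero for large $|x|$. Then
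$$M_\lambda\psi_jM_{j,\lambda}^{-1}\chi_j=\chi_j+[M_\lambda,\psi_j]M_{j,\lambda}^{-1}\chi_j .$$
Since $\nabla\psi_j=O(1/|x|)$, Lemma 1 shows that this is a parametrix for $\chi_j$. Summing gives a parametrix for $1$. By Lemma 3, $M_\lambda^{-1}$ continues meromorphically near $\lambda_0$. The poles contribute only countably many further exceptional points. ∎

## 5. Proof of Theorem A

An admissible coefficient has finitely many tangent cones up to rotation. Let $\mathcal T$ consist of $0$ and all real $\lambda_0$ at which the apex of one of these cones is not regular. This set is closed.

It is also countable. For polyhedral cones this is Proposition 6. At a smooth interface point, a flattening chart with differential $I$ at that point gives $B=I+o(1)$, while $w$ is locally bounded below. By Lemma 2(c), such a point is regular whenever the apex of a half-space is. Proposition 5 then handles cones over smooth domains.

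### Every point is regular at $\lambda_0\notin\mathcal T$

In case (P) this is Lemma 2(a). In case (C), normalise the chart $\Phi$, from the cone to $\Omega$, by $D\Phi(0)=I$. At a conical tip we then have $B=I+O(|y|)=I+o(w^2)$, since $2\beta<1$, and Lemma 2(c) applies.

For a cone with edges we first adjust the chart. Let $g=D\Phi^{\mathsf T}D\Phi$. For each edge ray $\mathbb R_+e$, with $|e|=1$, let $f_1,f_2\perp e$ be the unit vectors pointing along the adjacent faces. (The edge of a wedge counts as two rays.) Let $f_i(t)\in\mathbb R_+f_i+\mathbb Re$ be $g(te)$-orthogonal to $e$ and of the same $g(te)$-length as $e$.

Define $A_e(t)$ by $e\mapsto e$ and $f_i\mapsto f_i(t)$. It is smooth in $t$, and $A_e(0)=I$. Because the dihedral angle is constant, $A_e(t)^{\mathsf T}g(te)A_e(t)$ is a scalar matrix for $t\geq0$. Set
$$\Psi(y)=y+\sum_e\chi_e(y/|y|)\big(A_e(y\cdot e)-I\big)y ,$$
where $0\le\chi_e\le1$ are smooth, equal $1$ near $e$, and have small disjoint supports.

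Then $\Psi\in C^{1,1}$ and $D\Psi(0)=I$. Near $0$, $\Psi$ preserves the cone and its complement, since convex combinations of $I$ and $A_e(t)$ preserve the wedge at $e$. Also $\Psi(te)=te$ and $D\Psi(te)=A_e(t)$.

In the chart $\Phi\circ\Psi$, the matrix $B$ is therefore Lipschitz, and scalar on the edges. With $h=\frac13\operatorname{tr}B$ we get $B/h=I+O(\rho)=I+o(w^2)$. Lemma 2 gives regularity.

### Gluing

On the torus, a partition of unity gives a parametrix for $1$. Apply Lemma 3 to the form $\langle L_\lambda u,v\rangle-i\int u\,\overline{\int v}$, which is coercive for $\operatorname{Im}\lambda>0$. Its operator $A$ satisfies $\nabla A^{-1}\nabla^*=R(\lambda)$.

If $D\subset\mathbb R^n$, we obtain a parametrix for a cutoff $\chi$ equal to $1$ near $\operatorname{supp}a$. Take a smooth $\psi$ vanishing near $\operatorname{supp}a$ and equal to $1$ on $\operatorname{supp}(1-\chi)$. With the Dirichlet Laplacian $-\Delta:H\to H^*$, the operator $-\lambda^{-1}\psi(-\Delta)^{-1}(1-\chi)$ gives a parametrix for $1-\chi$. Apply Lemma 3 to $L_\lambda$, and use $\nabla L_\lambda^{-1}\nabla^*=R(\lambda)$.

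In both cases, $wR(\lambda)w$ continues meromorphically across each $\lambda_0\notin\mathcal T$, with principal parts of finite rank.

### Spectral conclusions

For real $\lambda_1$, the spectral theorem gives $-is\,wR(\lambda_1+is)w\to w\Pi_{\lambda_1}w$ strongly as $s\downarrow0$, where $\Pi_{\lambda_1}$ projects onto $\ker(T-\lambda_1)$. Multiplication by $w$ is injective and has dense range. So the real poles are simple, they are exactly the eigenvalues outside $\mathcal T$, and these have finite multiplicity. This proves (1), and (2) for $\gamma\ge\beta$.

Let $\gamma=\theta\beta$ with $0<\theta<1$, and let $\lambda_0\notin Z$. Expand at $\lambda_1=\lambda_0+is$, with $s$ small. The Taylor coefficients satisfy $\|wR(\lambda_1)^{k+1}w\|\le C(2s)^{-k}$, and $\|R(\lambda_1)^{k+1}\|\le s^{-k-1}$. The three-lines theorem, applied to $w^zR(\lambda_1)^{k+1}w^z$, gives
$$\|w^\theta R(\lambda_1)^{k+1}w^\theta\|\le C(2^\theta s)^{-k}.$$
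The disc of convergence thus contains $\lambda_0$, which proves (2).

By Stone's formula, the spectral measure of each vector $\Pi wF$, $F\in L^2$, has a real analytic density off $Z$. These vectors are dense in $\mathcal G$. The singular part of $T$ is therefore carried by the countable set $Z$, so it is pure point. Finally, $\sigma(T)\setminus\sigma_{ac}(T)\subset Z$, and every point of $\sigma_{ac}(T)$ is a condensation point. This proves (3). ∎

### Proof of the Corollary

We may take $\beta\le\gamma$. With $\lambda=1/(1-\kappa)$ we have $\varepsilon=(\kappa-1)(1_\Omega-\lambda)$. Put $R_\kappa=(\kappa-1)^{-1}R(\lambda)$.

The space $V=H_0(\operatorname{curl},D)\cap\mathcal G^\perp$ embeds compactly in $L^2(D)$ [17] and continuously in $H^1_{loc}(D)$. By (1), $w^{-1}:V\to L^2$ is compact. Testing with $\mathcal G$ and with $V$ shows that the Maxwell problem is equivalent to $E=e-R_\kappa(\varepsilon e+\omega^{-2}f)$, where $e\in V$ satisfies
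$$(\operatorname{curl}e,\operatorname{curl}v)-\omega^2\big((\varepsilon-\varepsilon R_\kappa\varepsilon)e,v\big)=(f-\varepsilon R_\kappa f,v)\qquad(v\in V).$$

Consider a negative $\kappa$ with $\lambda\notin Z$. By Theorem A, the left side continues near $\kappa$ as the identity plus a holomorphic compact operator on $V$. The right side continues for $f\in wL^2$.

For $\operatorname{Im}\kappa>0$ the problem has uniqueness. Indeed, if $f=0$, taking imaginary parts gives $E=0$ in $\Omega$. Then $(\Delta+\omega^2)E=0$ in $D$, so $E=0$ by analyticity. The analytic Fredholm theorem completes the proof. ∎

## 6. Proof of Theorem B

Let $T_\varphi$ be the operator with $a=1_{\Omega_\varphi}$, and put $I=(\frac12,\frac12+\frac\alpha{2\pi})$. We must show that $T_\varphi$ generically has purely singular continuous spectrum filling $I$.

The space $\mathcal X_M$ is complete, and $\varphi\mapsto T_\varphi$ is strongly continuous. Let $\mathcal S\subset\mathcal X_M$ consist of the smooth functions with support in the open unit ball. It is dense, by rescaling and mollification. For $\varphi\in\mathcal S$, $\mathcal K^*$ is compact, so $T_\varphi$ has pure point spectrum, which is discrete in $I$. We shall show that small ridges dissolve its eigenvalues.

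### 6.1 Black-hole waves on a circular bump

Let $k$ be the function on $[-1,1]$ whose graph is the circular arc above the axis meeting it at $\pm1$ at angle $\alpha$. Extend $k$ by zero. Its Lipschitz constant is $\tan\alpha<M$.

In the $z$-plane, let $\varepsilon=1-\lambda$ on $\{\operatorname{Im}z<\delta k(\operatorname{Re}z/\delta)\}$ and $\varepsilon=-\lambda$ elsewhere. Use the conformal coordinates
$$\tau+i\vartheta=\log\frac{z+\delta}{z-\delta}$$
on the cylinder $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$. The two regions become $0<\vartheta<\pi+\alpha$ and $-(\pi-\alpha)<\vartheta<0$. The corners $\pm\delta$ lie at $\tau=\pm\infty$.

For $\eta>0$ put $l_\pm=(\pi\pm\alpha)/2$ and $t_\pm=\tanh(\eta l_\pm)$, and define
$$\Theta(\vartheta)=\frac{\cosh\eta(|\vartheta|-l_\pm)}{\cosh\eta l_\pm}\qquad\text{for }0<\pm\vartheta<2l_\pm .$$
The bounded functions $\psi=e^{\pm i\eta\tau}\Theta(\vartheta)$ solve $\operatorname{div}(\varepsilon\nabla\psi)=0$ away from the corners when $(1-\lambda)t_+=\lambda t_-$. This condition reads
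$$\lambda=\frac12+\frac{\sinh\alpha\eta}{2\sinh\pi\eta},$$
and it defines a homeomorphism between $\eta\in(0,\infty)$ and $\lambda\in I$. It also gives $\int\varepsilon\Theta\,d\vartheta=0$.

Let $q$ be $\psi$ or $\psi-1$, and let $\sigma=\sigma(\tau)$ be Lipschitz with compactly supported derivative. Then
$$\Big|\int\varepsilon(q\nabla v-v\nabla q)\cdot\nabla\sigma\Big|\le C\|\sigma'\|_{L^2(\mathbb R)}\|\nabla v\|_{L^2(\operatorname{supp}\nabla\sigma)}. \tag{4}$$
To see this, compute on the cylinder, where $q$ and $\partial_\tau q$ are bounded. Since $\int\varepsilon\,\partial_\tau q\,d\vartheta=0$, we may subtract from $v$ its mean over each circle in the second term. Wirtinger's inequality then gives (4).

Now suppose $v\in H^1$ solves $-\operatorname{div}(\varepsilon\nabla v)=\varepsilon g$ in a disc $|z|<r_0$, with $g\in L^2$ and $4\delta<r_0$. Let $\chi$ be smooth, compactly supported in the disc, and equal to $1$ on $|z|\le r_0/2$. Then
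$$\int\varepsilon(q\nabla v-v\nabla q)\cdot\nabla\chi=\int\varepsilon g\chi q. \tag{5}$$
Indeed, let $\sigma_N$ pass linearly from $1$ on $|\tau|\le N$ to $0$ on $|\tau|\ge N+1$. Test the equation for $v$ with $\chi\sigma_Nq$ and the equation for $q$ with $\chi\sigma_Nv$, and subtract. By (4), the term containing $\nabla\sigma_N$ tends to zero. Identity (5) says that a finite-energy solution exchanges no flux with a black-hole wave.

### 6.2 Dissolving eigenvalues

**Proposition 7.** *Let $\varphi\in\mathcal S$ and let $J\subset I$ be compact. There are $\varphi_\delta\in\mathcal X_M$, tending to $\varphi$ as $\delta\to0$, such that:*

*(a) $\bar I\subset\sigma(T_{\varphi_\delta})$;*

*(b) any sequence of normalised eigenvectors of $T_{\varphi_\delta}$, with $\delta\to0$ and eigenvalues in $J$, tends weakly to zero.*

*Proof.* Write $z=x_1+ix_n$ and $y=(x_2,\dots,x_{n-1})$. If $n=2$, omit $y$ and take all functions of $y$ to be $1$. Choose an open box $U_1\times U'$ in the variables $(x_1,y)$ whose closure lies in the open unit ball and misses $\operatorname{supp}\varphi$. The boundary is flat there.

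**Choice of the ridges.** Let $\nabla u$ be an eigenvector of $T_\varphi$ with eigenvalue $\lambda\in J$. Then $u$ is smooth up to the flat patch from each side. Indeed, let $u_e$ be its exterior part and $\tilde u_i$ the reflection of its interior part. The harmonic functions $u_e-\tilde u_i$ and $-\lambda u_e+(1-\lambda)\tilde u_i$ have zero Dirichlet and zero Neumann data, respectively. They determine $u_e$ and $\tilde u_i$ because $\lambda\ne\frac12$.

Consider the $\mathbb C^2$-valued functionals
$$\ell_{s,\theta}(u)=\int(\partial_1u,\partial_nu)(s,y,0+)\,\theta(y)\,dy,\qquad s\in U_1,\ \theta\in C_c^\infty(U').$$
Suppose they all vanish on $u$. Then $\partial_1u$ has zero Cauchy data on the patch, so it vanishes in the connected exterior. Since $\nabla u\in L^2$, it follows that $\nabla u=0$ in a distant half-space, and hence in the whole exterior. As $\lambda\ne1$, this forces $\nabla u=0$.

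Only finitely many eigenspaces are involved, each of finite dimension. So there are finitely many pairs $(s_j,\theta_j)$, at least one, such that no eigenfunction with eigenvalue in $J$ is annihilated by all $\ell_{s_j,\theta_j}$. We may take the $\theta_j$ nonzero and, by continuity, the $s_j$ distinct.

Choose $\varrho\in C_c^\infty(U')$ with $0\le\varrho\le1$ and $\varrho=1$ near the supports of the $\theta_j$. Set
$$\varphi_\delta=\varphi+\varrho(y)\sum_j\delta\,k\big((x_1-s_j)/\delta\big).$$
The ridges have slope at most $\tan\alpha+O(\delta)$, so $\varphi_\delta\in\mathcal X_M$ for small $\delta$. There is a fixed $r_0>0$ such that, for $y$ near $\operatorname{supp}\theta_j$, the cross-section in $|z-s_j|<r_0$ is exactly that of §6.1. From now on fix $j$, translate $s_j$ to $0$, and write $\theta=\theta_j$.

**Proof of (a).** For $\lambda\in I$ put $u_N=\theta(y)\sigma(\tau/N)\psi$, where $0\ne\sigma\in C_c^\infty(1,2)$. Then $\|\nabla u_N\|^2\ge cN$ and $\|\nabla_yu_N\|=O(1)$. The equation for $\psi$ and (4) give
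$$\Big|\int\varepsilon\nabla_zu_N\cdot\nabla_zv\Big|\le CN^{-1/2}\|\nabla v\|\qquad(v\in C_c^\infty(\mathbb R^n)).$$
So $\|(T_{\varphi_\delta}-\lambda)\nabla u_N\|=O(1)$, and $\lambda$ lies in the spectrum.

**Proof of (b).** Let $\nabla u_\delta$ be normalised eigenvectors with eigenvalues $\lambda_\delta\in J$. Fix the additive constants so that $u_\delta$ is bounded in $H^1_{loc}$. Along a subsequence, $\lambda_\delta\to\lambda$ and $u_\delta\rightharpoonup u$. Strong convergence of the operators gives $T_\varphi\nabla u=\lambda\nabla u$. It suffices to prove that $\ell_{0,\theta}(u)=0$.

The functions
$$v_\delta=\int u_\delta\theta\,dy,\qquad g_\delta=\int u_\delta\Delta_y\theta\,dy$$
satisfy $-\operatorname{div}(\varepsilon_\delta\nabla v_\delta)=\varepsilon_\delta g_\delta$ in $|z|<r_0$. They converge to the corresponding functions $v,g$ weakly in $H^1$, and hence strongly in $L^4$.

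Apply (5) with $q=\psi-1$ and divide by $2\delta$. For $|z|\ge2\delta$ we have $\tau+i\vartheta=2\delta/z+O(\delta^3/|z|^3)$, and everywhere $|q|\le2$. Hence $|q|/\delta\le C/|z|$, and
$$\frac q{2\delta}\to\pm i\eta\,p_1+c\,p_2,\qquad p_1=\operatorname{Re}\frac1z,\quad p_2=\frac1\varepsilon\operatorname{Im}\frac1z .$$
Here $c=-\eta t_+(1-\lambda)\ne0$, and $\varepsilon$ now denotes the limiting coefficient. It equals $\varepsilon_i=1-\lambda$ below the real axis and $\varepsilon_e=-\lambda$ above it.

The convergence holds in $L^{4/3}$ by dominated convergence, and uniformly with first derivatives on $\operatorname{supp}\nabla\chi$. We may therefore pass to the limit. Using both signs, we obtain (5) for $v$ and $g$ with $q=p_1$ and with $q=p_2$.

Both $p_1$ and $p_2$ solve $\operatorname{div}(\varepsilon\nabla p)=0$ away from $0$. Green's formula on $|z|>t$ now gives
$$\lim_{t\to0}\int_{|z|=t}\varepsilon\,(p\,\partial_{|z|}v-v\,\partial_{|z|}p)\,ds=0\qquad(p=p_1,p_2).$$
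By the smoothness of $u$ on each side and the transmission conditions,
$$v=v(0)+b_1\operatorname{Re}z+b_2\,\varepsilon^{-1}\operatorname{Im}z+O(|z|^2).$$
The constant term contributes nothing to either integral. Direct integration shows that the two limits are
$$\pi(\varepsilon_i+\varepsilon_e)\,b_1\qquad\text{and}\qquad-\pi(\varepsilon_i^{-1}+\varepsilon_e^{-1})\,b_2 .$$
Since $\varepsilon_i+\varepsilon_e=1-2\lambda\ne0$, we get $b_1=b_2=0$, that is, $\ell_{0,\theta}(u)=0$. This holds for every $j$, so $\nabla u=0$. ∎

### 6.3 The category argument

For $F\in\mathcal G$, compact $J\subset I$ and $N\in\mathbb N$, let $\mathcal C(F,J,N)$ be the set of $\varphi$ for which $T_\varphi$ has an eigenvector $e$, with eigenvalue in $J$, such that $\|e\|\le1$ and $|(F,e)|\ge1/N$.

This set is closed, by weak compactness and strong continuity. It has empty interior, by Proposition 7(b) and the density of $\mathcal S$. Let $F$ run through a countable dense set, $J$ through an exhaustion of $I$, and $N$ through $\mathbb N$. It follows that a dense $G_\delta$ set of $\varphi$ has no eigenvalue in $I$.

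We now use Simon's result [16, §1]. In a complete metric space of self-adjoint operators on a separable Hilbert space, in which convergence implies strong resolvent convergence, each of the following conditions defines a $G_\delta$ set:

* having no absolutely continuous spectrum in a given open set;
* having spectrum that contains a given closed set.

The first condition, for $I$, holds on the dense set $\mathcal S$. The second, for $\bar I$, holds on a dense set by Proposition 7(a). By Baire's theorem, the three dense $G_\delta$ sets have a dense $G_\delta$ intersection. On it, $T_\varphi$ has purely singular continuous spectrum filling $I$. Passing to $\mathcal K^*$ proves Theorem B. ∎

## References

For a survey of the spectral theory of $\mathcal K^*$, see [4].

1. A.-S. Bonnet-Ben Dhia, L. Chesnel, X. Claeys, *Radiation condition for a non-smooth interface between a dielectric and a metamaterial*, Math. Models Methods Appl. Sci. 23 (2013).
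2. A.-S. Bonnet-Ben Dhia, L. Chesnel, M. Rihani, *Maxwell's equations with hypersingularities at a conical plasmonic tip*, arXiv:2010.08472.
3. A.-S. Bonnet-Ben Dhia, L. Chesnel, M. Rihani, *Maxwell's equations with hypersingularities at a negative index material conical tip*, arXiv:2305.01982.
4. K. Ando, H. Kang, Y. Miyanishi, M. Putinar, *Spectral analysis of Neumann–Poincaré operator*, arXiv:2003.14387.
5. S. N. Chandler-Wilde, R. Hagger, K.-M. Perfekt, J. A. Virtanen, *On the spectrum of the double-layer operator on locally-dilation-invariant Lipschitz domains*, Numer. Math. 153 (2023).
6. M. de León-Contreras, K.-M. Perfekt, *The quasi-static plasmonic problem for polyhedra*, arXiv:2103.13071.
7. C. Gérard, *Resonance theory for periodic Schrödinger operators*, Bull. Soc. Math. France 118 (1990), 27–54.
8. J. Helsing, H. Kang, M. Lim, *Classification of spectra of the Neumann–Poincaré operator on planar domains with corners by resonance*, Ann. Inst. H. Poincaré Anal. Non Linéaire 34 (2017), 991–1011.
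9. J. Helsing, K.-M. Perfekt, *The spectra of harmonic layer potential operators on domains with rotationally symmetric conical points*, J. Math. Pures Appl. 118 (2018).
10. J. Helsing, K.-M. Perfekt, *On the polarizability and capacitance of the cube*, arXiv:1203.5997.
11. H. Kang, M. Lim, S. Yu, *Spectral resolution of the Neumann–Poincaré operator on intersecting disks and analysis of plasmon resonance*, arXiv:1501.02952.
12. D. Khavinson, M. Putinar, H. S. Shapiro, *Poincaré's variational problem in potential theory*, Arch. Ration. Mech. Anal. 185 (2007).
13. W. Li, K.-M. Perfekt, S. P. Shipman, *Infinitely many embedded eigenvalues for the Neumann–Poincaré operator in 3D*, arXiv:2009.04371.
14. K.-M. Perfekt, *The transmission problem on a three-dimensional wedge*, Arch. Ration. Mech. Anal. 231 (2019).
15. K.-M. Perfekt, *Plasmonic eigenvalue problem for corners: limiting absorption principle and absolute continuity in the essential spectrum*, arXiv:1911.12294.
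16. B. Simon, *Operators with singular continuous spectrum: I. General operators*, Ann. of Math. 141 (1995), 131–145.
17. C. Weber, *A local compactness theorem for Maxwell's equations*, Math. Methods Appl. Sci. 2 (1980).
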